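# The strong Feller property for SDEs with multiplicative stable noise and measurable coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $dX_t=A(X_{t-})\,dZ_t$, where $Z$ is any nondegenerate symmetric $\alpha$-stable process with $0<\alpha<2$, for instance the cylindrical one. We assume only that $A$ is Borel, bounded and uniformly nondegenerate. We prove that a Markov solution exists and that every Markov solution satisfies $|P_tf(x)-P_tf(y)|\le Ct^{-\gamma/\alpha}|x-y|^\gamma\|f\|_\infty$ for some $\gamma>0$. The main step is a Krylov estimate for arbitrary, possibly singular, spectral measures, which we derive from an entropy inequality.

## 1. Introduction

Let $\alpha\in(0,2)$. Let $Z$ be a symmetric $\alpha$-stable Lévy process in $\mathbb R^d$ whose Lévy measure is not supported in a hyperplane. It is *cylindrical* if its coordinates are independent standard stable processes. Consider
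$$dX_t=A(X_{t-})\,dZ_t,\qquad X_0=x,\tag{1}$$
where $A=(a_{ij})$ is Borel and, for some $\eta_1,\eta_2>0$,
$$|a_{ij}(x)|\le\eta_1,\qquad |\det A(x)|\ge\eta_2\qquad(x\in\mathbb R^d).\tag{2}$$
A *Markov solution* is a family $(\mathbb P^x)_{x\in\mathbb R^d}$ of laws of weak solutions such that $P_tf(x)=\mathbb E^xf(X_t)$ is a semigroup on the bounded Borel functions. We are interested in the estimate
$$|P_tf(x)-P_tf(y)|\le C\,t^{-\gamma/\alpha}|x-y|^\gamma\|f\|_\infty .\tag{3}$$

### Previous results

For cylindrical noise, the following is known.

* **Lipschitz $A$.** Kulczycki, Ryznar and Sztonyk [KRS, Theorem 1.1] proved (3) on bounded time intervals for $\gamma<\alpha<1$. Chen, Hao and Zhang [CHZ] obtained $C^\gamma$ estimates for all $\alpha\in(0,2)$ and $\gamma<\alpha+\min(\alpha,1)$. This gives a gradient estimate for $\alpha>1/2$, and they asked whether that restriction can be dropped.
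* **Hölder $A$.** The strong Feller property was proved by Knopova, Kulik and Schilling [KKS] and by Kulczycki, Kulik and Ryznar [KKR], in more general models.
* **Continuous $A$.** Bass and Chen proved weak existence and uniqueness [BC1], and Hölder continuity of bounded harmonic functions [BC2]. Their exponent and constant depend on the modulus of continuity of $A$, because their Krylov estimate requires small oscillation.

Hölder estimates for nondivergence nonlocal equations with measurable coefficients are available when the jump kernel has a density that is bounded below on a fixed proportion of each annulus [BL, CS, SS]. This excludes cylindrical noise, whose jumps lie on $d$ lines that move with $x$. Integral estimates of Aleksandrov type are known for a special class of absolutely continuous kernels [GS], and they fail for general uniformly elliptic kernels [ABP].

### New results

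We remove every continuity assumption on $A$.

**Theorem 1.** There are $\gamma\in(0,1)$, $q<\infty$ and $C$, depending only on $\eta_1,\eta_2$ and the law of $Z$, such that the following holds for every Borel $A$ satisfying (2).

**(a)** Equation (1) has a Markov solution.

**(b)** Every Markov solution satisfies (3) for all $t>0$, $x,y\in\mathbb R^d$ and bounded Borel $f$. Moreover
$$\sup_x|P_tf(x)|\le Ct^{-d/(\alpha q)}\|f\|_{L^q}.$$
In particular it is strong Feller and has transition densities.

**(c)** Suppose also that $A$ has vanishing mean oscillation (VMO), that is,
$$\lim_{r\to0}\ \sup_x\ r^{-2d}\int_{B_r(x)}\int_{B_r(x)}|A(y)-A(z)|\,dy\,dz=0 .$$
Then (3) holds on each interval $0<t\le\tau$ with every exponent in $(0,\min(\alpha,1))$. The constant then also depends on the exponent, on $\tau$ and on the rate in this limit.

Uniformly continuous coefficients are VMO, so (c) contains [KRS, Theorem 1.1]. To my knowledge all three parts are new for cylindrical noise when $d\ge2$. So are the general Krylov and Krylov–Safonov estimates behind them (Theorems 3 and 4). We do not claim uniqueness in law for discontinuous $A$.

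The next result limits the possible exponents.

**Proposition 2.** Let $d=2$ and let $Z$ be cylindrical.

**(i)** If $\alpha<1$, then for every $\gamma>0$ there is a Borel $A$, satisfying (2) for some $\eta_1,\eta_2$, such that no Markov solution satisfies (3) at $t=1$.

**(ii)** If $\alpha<1/2$, there is a smooth periodic $A$ with $\det A=1$ such that (3) fails on $0<t\le1$ for every $\gamma\in(2\alpha,1]$.

By (i), a small exponent in Theorem 1(b) is unavoidable. By (ii), the threshold $2\alpha$ of [CHZ] is optimal for $\alpha<1/2$, and their gradient estimate does not extend to that range.

### Method and credit

The new ingredient is Proposition 6. At a single scale, a jump whose direction depends on the position can concentrate the law. But a stable kernel uses the same distribution of directions at all scales, so these losses telescope. Their sum is controlled by the mutual information between the position and a noisy copy of the direction.

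Testing a Fokker–Planck equation against the logarithm of its solution is classical; see [BKR]. Summing entropy gains over scales is in the spirit of [H], and heat-flow regularization of PDE-constrained measures is used in [VM]. The passage from a Krylov estimate to Hölder continuity follows Krylov and Safonov [KS], and Lemma 5 adapts an idea from [BC2]. A similar programme for kinetic diffusions was recently carried out in [HZ].

## 2. Admissible processes

Fix $\lambda\in(0,1]$. Let $\mathfrak S$ be the set of symmetric probability measures $\sigma$ on the closed unit ball such that
$$\int(v\cdot\xi)^2\,\sigma(dv)\ge\lambda|\xi|^2\qquad(\xi\in\mathbb R^d).$$
This set is convex and weakly compact. For $\phi\in C_b^2$ put
$$L_\sigma\phi(x)=\int_0^\infty\Big[\int\big(\phi(x+rv)-\phi(x)\big)\,\sigma(dv)\Big]\frac{dr}{r^{1+\alpha}} .$$
By symmetry, the bracket is $O(\|\phi\|_{C^2}(r^2\wedge1))$.

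Filtrations satisfy the usual conditions. A càdlàg adapted process $X$ is *admissible* if there is a progressively measurable $\mathfrak S$-valued process $(\sigma_t)$ such that
$$\phi(X_t)-\int_0^tL_{\sigma_s}\phi(X_s)\,ds$$
is a martingale for every $\phi\in C_b^2$. The initial law is arbitrary. Admissibility is preserved by translations and by the scaling $X_t\mapsto r^{-1}X_{r^\alpha t}$. It is also preserved by restarting at a stopping time $S$, conditionally on an event of $\mathcal F_S$ of positive probability on which $S<\infty$.

The generator of $Z$ is $L_\pi$ for a symmetric probability measure $\pi$ on a sphere of suitable radius. The generator of (1) is therefore $L_{\sigma(x)}$, where $\sigma(x)$ is the image of $\pi$ under $A(x)$. After dividing $X$ by a fixed constant, (2) gives $\sigma(x)\in\mathfrak S$, with $\lambda$ depending only on $\eta_1,\eta_2,\pi$. So we may assume that weak solutions of (1) are admissible.

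Unless indicated otherwise, constants depend only on $d,\alpha,\lambda$. We write $|E|$ for Lebesgue measure.

**Theorem 3 (Krylov estimate).** There are $p\in(1,\infty)$ and $C$ such that, for every admissible $X$, every $T>0$ and every Borel $F$,
$$\mathbb E\int_0^T|F(t,X_t)|\,dt\le C\,T^{1-\frac{d+\alpha}{\alpha p}}\|F\|_{L^p([0,T]\times\mathbb R^d)} .$$

**Theorem 4 (Krylov–Safonov estimate).** There are $\gamma\in(0,1)$ and $C$ with the following property. Let $u$ be bounded and Borel on $[0,1]\times\mathbb R^d$, and let $K\ge0$. Suppose that for each $(t,x)\in[0,1)\times B_1$ there are an admissible $X$ with $X_0=x$ and a random time $\zeta\le\infty$, not smaller than the exit time of $X$ from $B_1$, such that
$$\big|\mathbb E\,u(t+(s\wedge\zeta),X_{s\wedge\zeta})-u(t,x)\big|\le Ks\qquad(0\le s\le1-t).$$
Then, for all $(t,x)\in[0,1]\times\mathbb R^d$,
$$|u(t,x)-u(0,0)|\le C(\|u\|_\infty+K)\,(|x|+t^{1/\alpha})^\gamma .$$

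We begin with two elementary facts. Every admissible process satisfies
$$\mathbb P\Big(\sup_{s\le t}|X_s-X_0|\ge R\Big)\le CtR^{-\alpha}.\tag{4}$$
Indeed, by scaling, conditioning and translation we may assume $R=1$ and $|X_0|\le1/4$. Then apply optional stopping to a smooth $\phi$ with values in $[0,1]$ that vanishes on $B_{1/4}$ and equals $1$ outside $B_{1/2}$. By (4), the supremum has uniformly bounded moments of each order less than $\alpha$ when $t$ is bounded.

**Lemma 5.** Given $0<\varepsilon\le R$ and $0<t_0\le t_1$, there is $c>0$, depending also on these numbers, with the following property. If $X$ is admissible and $|X_0-y|\le R$ a.s., then $\mathbb P(|X_t-y|\le\varepsilon)\ge c$ for all $t\in[t_0,t_1]$.

*Proof.* Take $y=0$, and put $a=\sqrt{\lambda/2}$ and $\delta=a^2/80$. We first show that, for some $c,h_0>0$,
$$|X_0|\le1\text{ a.s.}\quad\Longrightarrow\quad\mathbb P(|X_h|\le1-\delta)\ge ch\qquad(0<h\le h_0).\tag{5}$$
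Conditionally on $|X_0|<1-2\delta$, this follows from (4). So assume $1-2\delta\le|X_0|\le1$.

For every unit vector $e$ and $\sigma\in\mathfrak S$ we have $\lambda\le a^2+\sigma\{|v\cdot e|\ge a\}$. Hence $\sigma\{v\cdot e\ge a\}\ge\lambda/4$. If $e=-X_0/|X_0|$, $v\cdot e\ge a$ and $a/4\le r\le a/2$, then
$$|X_0+rv|^2\le1-ra+r^2\le1-a^2/8,$$
so $|X_0+rv|\le1-5\delta$.

Choose a smooth $\phi$ with values in $[0,1]$, equal to $1$ on $B_{1-4\delta}$ and to $0$ outside $B_{1-3\delta}$. For $|x-X_0|<\delta$ we have $\phi(x)=0$, and therefore $L_\sigma\phi(x)\ge c$ for all $\sigma\in\mathfrak S$. Also $|L_\sigma\phi|\le C$ everywhere. By (4), $\mathbb E\phi(X_h)\ge ch-Ch^2$, which proves (5).

Now fix $n$ with $(1-\delta)^nR\le\varepsilon$ and $t_1/n\le h_0\varepsilon^\alpha$. Apply (5) on $n$ successive time intervals of length $t/n$, rescaled to the radii $\max((1-\delta)^kR,\varepsilon)$, $0\le k<n$. Each step succeeds with conditional probability at least $ct_0/(nR^\alpha)$. ∎

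## 3. The entropy inequality

We work on the torus $\mathbb T=\mathbb R^d/\mathbb Z^d$. For a smooth positive probability density $f$ on $\mathbb T$, set
$$H(f)=\int f\log f\ge0,\qquad J(f)=\int\frac{|\nabla f|^2}{f}.$$
Both functionals are convex and translation invariant. Let $G_s$ be the centred Gaussian density with covariance $sI$, and let $g_s$ be its periodization. Integration by parts gives de Bruijn's identity
$$\tfrac{d}{ds}H(G_s*f)=-\tfrac12J(G_s*f).\tag{6}$$

In this section $(X,V)$ is a pair of random vectors such that the conditional law of $V$ given $X$ belongs to $\mathfrak S$. Fix $\varepsilon>0$. For $s,r\ge0$ define
$$f_s(y)=\mathbb E\,g_{s+\varepsilon}(y-X),\qquad p_{s,r}(y)=\mathbb E\,g_{s+\varepsilon}(y-X-rV).$$
These densities lie between $\min g_\varepsilon>0$ and $\max g_\varepsilon$. Since $\|g_{s+\varepsilon}-1\|_{C^2}\le C_\varepsilon e^{-s}$ and $V$ is conditionally symmetric,
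$$\|p_{s,r}-f_s\|_\infty+|H(p_{s,r})-H(f_s)|\le C_\varepsilon e^{-s}(r^2\wedge1).\tag{7}$$
Thus the following integral converges absolutely for every $\rho>0$:
$$\Gamma(\rho)=\int_0^\infty\big[H(f_s)-H(p_{s,\rho\sqrt s})\big]\frac{ds}{s}.$$

**Proposition 6.** There are $\rho_0\in(0,1)$ and $C$, depending only on $d$ and $\lambda$, such that
$$\Gamma(\rho)\ge\rho^2\Big(\frac\lambda2H(f_0)-C\Big)\qquad(0<\rho\le\rho_0),\tag{8}$$
$$\Gamma(\rho)\ge-C\log^2(2+\rho)\qquad(\rho\ge\rho_0).\tag{9}$$

*Proof of (8).* For functions $u_s(y)$ define
$$\|u\|_*^2=\int_0^\infty\!\!\int_{\mathbb T}\frac{|u_s|^2}{f_s}\,dy\,ds .$$
Put $h=\|\nabla f\|_*$. By (6), $h^2=2H(f_0)$.

For a multi-index $\mu$, let
$$M^\mu_s(y)=\mathbb E[V^\mu g_{s+\varepsilon}(y-X)],\qquad m^\mu=M^\mu/f .$$
Then $|m^\mu|\le1$, and $M^\mu=0$ when $|\mu|$ is odd. The matrix with entries $m^{ij}:=m^{e_i+e_j}$ is at least $\lambda I$.

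Both $M^\mu$ and $f$ solve $\partial_su=\frac12\Delta u$. Integrating by parts,
$$\frac d{ds}\int\frac{(M^\mu)^2}{f}=\int\Big(m^\mu\Delta M^\mu-\tfrac12(m^\mu)^2\Delta f\Big)=-\int f|\nabla m^\mu|^2 .$$
The quantity being differentiated lies in $[0,1]$. Therefore
$$\|f\nabla m^\mu\|_*\le1,\qquad\|\nabla M^\mu\|_*\le h+1.\tag{10}$$

Next we bound higher derivatives. If $u$ solves the same heat equation, then $\partial^\nu u_s=\partial^\nu G_{s/2}*u_{s/2}$. Cauchy–Schwarz gives
$$(\partial^\nu u_s)^2\le f_s\cdot\Big(\frac{(\partial^\nu G_{s/2})^2}{G_{s/2}}*\frac{u_{s/2}^2}{f_{s/2}}\Big).$$
The norm formula for Hermite polynomials reads $\int(\partial^\nu G_t)^2/G_t=\nu!\,t^{-|\nu|}$. Hence
$$\|s^{|\nu|/2}\partial^\nu u\|_*^2\le2^{|\nu|+1}\nu!\,\|u\|_*^2.$$
Applying this to the first derivatives of $M^\mu$ and using (10), we get
$$\|s^{(|\nu|-1)/2}\partial^\nu M^\mu\|_*\le2^{|\nu|/2}\sqrt{\nu!}\,(h+1)\qquad(|\nu|\ge1).\tag{11}$$

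Let $\rho\le1$ and write $p=p_{s,\rho\sqrt s}$. Since $g_{s+\varepsilon}$ is entire, Taylor's formula gives
$$p-f=\sum_{|\mu|=2,4,\dots}\frac{(\rho\sqrt s)^{|\mu|}}{\mu!}\,\partial^\mu M^\mu,\tag{12}$$
uniformly on $\mathbb T$ for each $s$. From $\log z\le z-1$ we have $\int p\log(p/f)\le\int(p-f)^2/f$, and so
$$H(f)-H(p)\ge-\int(p-f)\log f-\int\frac{(p-f)^2}{f}.\tag{13}$$

Integrate (13) against $ds/s$. By (11) and (12), the last term contributes in absolute value
$$\|s^{-1/2}(p-f)\|_*^2\le(h+1)^2\Big(\sum_{|\mu|\ge2}\frac{(\sqrt2\rho)^{|\mu|}}{\sqrt{\mu!}}\Big)^2\le C\rho^4(h+1)^2 .$$

In the other term, insert (12) and move one derivative onto $\log f$. For $|\mu|\ge4$, use Cauchy–Schwarz and (11) with $\nu=\mu-e_i$, where $\mu_i\ge1$. This bounds the contribution of $\mu$ in absolute value by
$$(\sqrt2\rho)^{|\mu|}(\mu!)^{-1/2}\,h(h+1).$$
These bounds sum to at most $C\rho^4(h+1)^2$. By (10), the terms with $|\mu|=2$ contribute
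$$\frac{\rho^2}2\sum_{i,j}\int_0^\infty\!\!\int\Big(m^{ij}\frac{\partial_if\,\partial_jf}{f}+\partial_jm^{ij}\,\partial_if\Big)dy\,ds\ge\frac{\rho^2}2(\lambda h^2-d^2h).$$
Altogether,
$$\Gamma(\rho)\ge\tfrac12\rho^2(\lambda h^2-d^2h)-C\rho^4(h+1)^2 .$$
For $\rho\le\rho_0$ with $\rho_0$ small, this is at least $\rho^2(\lambda h^2/4-C)$. This is (8).

*Proof of (9).* Define $\kappa\in(0,1/2)$ by $\log\frac1{1-\kappa}=\lambda\rho_0^2/2$. Let $N,N'$ be independent standard Gaussian vectors, independent of $(X,V)$. Put
$$\Lambda=(\rho/\rho_0)^2\ge1,\qquad U=V+\frac{\sqrt\kappa}{\rho}N',\qquad Y_\tau=X+\sqrt{\tau+\varepsilon}\,N\pmod{\mathbb Z^d}.$$
The important point is that $U$ does not depend on the scale $s$.

Let $f^U_\tau$ be the conditional density of $Y_\tau$ given $U$, and put $\psi(\tau)=\mathbb EH(f^U_\tau)$. By (6), $\psi'(\tau)=-\frac12\mathbb EJ(f^U_\tau)$, and $\psi$ decreases to $0$.

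The difference $\psi(0)-H(f_0)$ is the mutual information $I(Y_0;U)$. Since $Y_0$ and $U$ are conditionally independent given $V$, the data processing inequality applies. Gaussians maximize Shannon entropy at fixed covariance, and $|V|\le1$. These two standard facts [CT] give
$$0\le\psi(0)-H(f_0)\le I(V;U)\le\frac d2\log\Big(1+\frac{\rho^2}\kappa\Big).\tag{14}$$

Fix $s>0$ and let $r=\rho\sqrt s$, so that $rU=rV+\sqrt{\kappa s}\,N'$. For $\tau\ge s$, the density of $Y_{\tau-\kappa s}+rU$ is therefore $p_{\tau,r}$. In other words,
$$p_{\tau,r}=\mathbb E\,f^U_{\tau-\kappa s}(\,\cdot-rU).$$
Convexity and translation invariance of $J$ give $J(p_{\tau,r})\le-2\psi'(\tau-\kappa s)$. Integrating over $s\le\tau\le\Lambda s$, and using (6) and the monotonicity of $\psi$, we obtain
$$H(p_{s,r})-H(p_{\Lambda s,r})\le\psi((1-\kappa)s)-\psi(\Lambda s).\tag{15}$$

Since $\rho_0\sqrt{\Lambda s}=\rho\sqrt s$, a change of variable shows that
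$$\Gamma(\rho_0)=\int_0^\infty\big[H(f_{\Lambda s})-H(p_{\Lambda s,\rho\sqrt s})\big]\frac{ds}s .$$
Subtract this from $\Gamma(\rho)$ and use (15). Frullani's formula
$$\int_0^\infty[\psi(as)-\psi(bs)]\,\frac{ds}s=\psi(0)\log\frac ba$$
applies both to $\psi$ and to $s\mapsto H(f_s)$. With (14) it yields
$$\begin{aligned}\Gamma(\rho)-\Gamma(\rho_0)&\ge H(f_0)\log\Lambda-\psi(0)\log\frac{\Lambda}{1-\kappa}\\&\ge-\frac{\lambda\rho_0^2}2H(f_0)-\frac d2\log\Big(1+\frac{\rho^2}\kappa\Big)\log(2\Lambda).\end{aligned}$$
Now add (8) at $\rho_0$. The terms containing $H(f_0)$ cancel, and (9) follows. ∎

## 4. The Krylov estimate

**Lemma 7.** There is a nondecreasing function $\omega$ with $\omega(0+)=0$ such that, for every admissible $X$ and Borel $E\subset[0,2]\times\mathbb R^d$,
$$\mathbb E\int_0^2\mathbf 1_E(t,X_t)\,dt\le\omega(|E|).$$

*Proof.* For each $t$, apply Section 3 to $(X_t,V_t)$, where $V_t$ has conditional law $\mathbb E[\sigma_t\mid X_t]\in\mathfrak S$ given $X_t$. Denote the resulting objects by $f^t_s$, $p^t_{s,r}$ and $\Gamma_t$. Explicitly,
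$$p^t_{s,r}(y)=\mathbb E\int g_{s+\varepsilon}(y-X_t-rv)\,\sigma_t(dv).$$
The martingale property for $\phi=g_{s+\varepsilon}(y-\cdot)$ shows that $f^t_s(y)$ is Lipschitz in $t$, with
$$\partial_tf^t_s=\int_0^\infty(p^t_{s,r}-f^t_s)\frac{dr}{r^{1+\alpha}}\quad\text{for a.e. }t.$$
By convexity, $\int(p-f)(1+\log f)\le H(p)-H(f)$. Hence
$$H(f^2_s)-H(f^0_s)\le\int_0^2\!\!\int_0^\infty\big[H(p^t_{s,r})-H(f^t_s)\big]\frac{dr}{r^{1+\alpha}}\,dt .$$

Multiply by $s^{\alpha/2-1}$, integrate over $s>0$, and substitute $r=\rho\sqrt s$. Fubini's theorem applies by (7). Since $H(f_s^2)\ge0$,
$$\int_0^2\!\!\int_0^\infty\Gamma_t(\rho)\frac{d\rho}{\rho^{1+\alpha}}\,dt\le\int_0^\infty s^{\alpha/2-1}H(f^0_s)\,ds\le\int_0^\infty s^{\alpha/2-1}\log\|g_s\|_\infty\,ds .$$
The last integral is finite, because $\log\|g_s\|_\infty$ is $O(\log(1/s))$ near $0$ and decays exponentially at infinity. By Proposition 6 and $0<\alpha<2$, the inner integral on the left is at least $cH(f^t_0)-C$. Thus
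$$\int_0^2H(f^t_0)\,dt\le C,\qquad\text{uniformly in }\varepsilon .$$

Let $F:[0,2]\times\mathbb T\to[0,1]$ be continuous and let $M\ge1$. We have $MFf\le f\log f-f+e^{MF}$ and $e^{MF}\le1+e^MF$. Integrate with $f=f_0^t$ and let $\varepsilon\to0$ to get
$$\mathbb E\int_0^2F(t,X_t)\,dt\le\frac1M\Big(C+e^M\iint F\Big).$$
By regularity of finite measures, this extends to Borel $F$. Projection to the torus does not increase the measure of $E$. So we may take $\omega(m)=\inf_{M\ge1}(C+e^Mm)/M$. ∎

For $z=(t,x)$, let $Q_r(z)=(t-r^\alpha,t+r^\alpha)\times B_r(x)$. These are the balls of the metric $\max(|t-t'|^{1/2},|x-x'|^{\alpha/2})$, for which Lebesgue measure is doubling. The Vitali covering lemma and the Lebesgue density theorem therefore apply to them.

*Proof of Theorem 3.* Put
$$\mathfrak m(E)=\mathbb E\int_0^\infty e^{-t}\mathbf 1_E(t,X_t)\,dt,\qquad\Phi(m)=\sup_{|E|\le m}\mathfrak m(E)\le1 .$$
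We will find $\eta>0$ and $N\ge2$ such that
$$\Phi(m)\le\tfrac12\Phi(Nm)\qquad(0<m\le\eta/2).\tag{16}$$

Let $\eta<|Q_1|$, to be fixed below. By inner regularity it suffices to consider a compact $E$ with $|E|\le m$. Choose an open $O\supset E$ with $|O|\le2m\le\eta$. By continuity in $r$, each $z\in E$ has a radius $r\in(0,1]$ with
$$|O\cap Q_r(z)|=\eta r^{d+\alpha}.$$
Choose finitely many such cylinders $Q^i=Q_{r_i}(z_i)$ so that the $Q_{r_i/2}(z_i)$ cover $E$. By Vitali's lemma, $\widetilde E=\bigcup_i Q^i$ satisfies $|\widetilde E|\le C|O|/\eta\le Nm$, where $N=N(\eta)\ge2$.

Set $T_0=0$ and define recursively:

* $S_n$, the first time $t\ge T_{n-1}$ with $(t,X_t)\in E$;
* $i_n$, the least $i$ with $(S_n,X_{S_n})\in Q_{r_i/2}(z_i)$;
* $T_n$, the first time $t\ge S_n$ with $(t,X_t)\notin Q^{i_n}$.

The space-time displacement between $S_n$ and $T_n$ is bounded below, and paths have left limits. So these times do not accumulate. The disjoint intervals $[S_n,T_n)$ contain all visits to $E$, and during them the path stays in $\widetilde E$.

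Fix a small $\delta\in(0,1]$ and consider an event
$$D=\{i_n=i,\ k\delta\le S_n<(k+1)\delta\}$$
of positive probability. Because $E$ is compact in $O$ and the cover is finite, we can choose $\delta$ so that on every such event, for $0\le s<T_n-S_n$,
$$(S_n+s,X_{S_n+s})\in E\quad\Longrightarrow\quad(k\delta+s,X_{S_n+s})\in O\cap Q^i .$$
Also $T_n-S_n\le2r_i^\alpha$ on $D$. Applying Lemma 7 and (4) to the restarted and rescaled process gives
$$\mathbb E\Big[\int_{S_n}^{T_n}\mathbf 1_E(t,X_t)\,dt\,\Big|\,D\Big]\le\omega(\eta)r_i^\alpha,\qquad\mathbb E[T_n-S_n\mid D]\ge cr_i^\alpha .$$
On $D$, the weight $e^{-t}$ lies in $[e^{-k\delta-3},e^{-k\delta}]$ for $t\in[S_n,T_n)$. Summing over $n,i,k$ yields
$$\mathfrak m(E)\le e^3c^{-1}\omega(\eta)\,\mathfrak m(\widetilde E).$$
For small $\eta$ this proves (16).

Iterating (16) gives $\Phi(m)\le Cm^\theta$ with $\theta=\log2/\log N$. Let $p=2/\theta$. If $\|F\|_p\le1$, Chebyshev's inequality gives
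$$\int|F|\,d\mathfrak m\le1+\int_1^\infty\Phi(a^{-p})\,da\le C .$$
This proves the case $T=1$, and scaling gives the rest. ∎

## 5. The Hölder estimate

**Lemma 8.** There is $c_*\in(0,1)$ with the following property. Let $w:[0,3]\times\mathbb R^d\to[0,1]$ be Borel. Suppose that for each $(t,x)\in[0,3)\times B_2$ there is an admissible $X$ with $X_0=x$ and
$$w(t,x)\ge\mathbb E\,w(t+s,X_s)-c_*\qquad(0\le s\le3-t).\tag{17}$$
If $w\ge1/2$ on at least half of $(2,3)\times B_1$, then $w\ge c_*$ on $[0,1]\times B_1$.

*Proof.* For $z=(t,x)$ let
$$D_k(z)=(t-2\cdot4^{-k},\,t-4^{-k})\times B_{4^{-k/\alpha}}(x).$$
Say that $E$ *fills* $D$ if $|D\setminus E|\le\eta|D|$, where $\eta$ is a new small constant.

**Step 1.** There are $\eta,c_1\in(0,1)$ with the following property. Suppose that $D_k(z)\cup D_{k+1}(z)\subset(0,3)\times B_2$, that $\{w\ge a\}$ fills $D_{k+1}(z)$, and that $c_*\le c_1a$. Then $w\ge c_1a$ on all of $D_k(z)$.

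To see this, rescale to $k=0$ and start the process from $(t',x')\in D_0(z)$. The values of $s$ for which $t'+s$ is a time of $D_1(z)$ form an interval $I\subset[1/2,7/4]$ of length $1/4$. Lemma 5 gives $c_1$ such that
$$\mathbb P\big((t'+s,X_s)\in D_1(z)\big)\ge3c_1\qquad(s\in I).$$
By Lemma 7, the average over $s\in I$ of the probability that $(t'+s,X_s)\in D_1(z)\cap\{w<a\}$ is at most $4\omega(\eta|D_1|)$. Choose $\eta$ so that this is at most $c_1$. Averaging (17) over $I$ gives $w(t',x')\ge2c_1a-c_*\ge c_1a$.

**Step 2.** Let $n$ be an integer to be fixed below. Choose $k_0$ so that $2\cdot4^{-k_0}$ and $4^{-k_0/\alpha}$ are at most $1/(2n)$. For $0\le j\le n$ put
$$U_j=\Big(2-\frac j{2n},\,3\Big)\times B_{1+j/(2n)},\qquad a_j=\tfrac12c_1^j,\qquad E_j=U_j\cap\{w\ge a_j\}.$$
The sets $E_j$ increase. If $j<n$, $z\in U_j$ and $k\ge k_0$, then $D_k(z)\subset U_{j+1}$. We will choose $c_*\le a_n$.

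We claim that, for some $j<n$ and $z\in E_j$, the set $E_j$ fills $D_{k_0+1}(z)$. Suppose not, and fix $j<n$.

The set $D_k(z)$ occupies a fixed proportion of $Q_r(z)$, where $r^\alpha=2\cdot4^{-k}$. By the density theorem, for a.e. $z\in E_j$ the set $E_j$ fills $D_k(z)$ for all large $k$. Let $k(z)>k_0$ be the largest index for which it does not. By Step 1, $D_{k(z)}(z)\subset E_{j+1}$. By the choice of $k(z)$, more than a fraction $\eta$ of this cylinder lies outside $E_j$.

Vitali's lemma, applied to the enclosing cylinders $Q_r(z)$, selects disjoint sets $D_{k(z)}(z)$ of total measure at least $c|E_j|$. Hence
$$|E_{j+1}|\ge(1+c\eta)|E_j|,$$
with $c$ independent of $n$. Fix $n$ so that $(1+c\eta)^n|B_1|/2>3|B_2|$. Then $|E_n|>|U_n|$, a contradiction. This proves the claim.

**Step 3.** By the claim and Step 1, $w\ge a_n$ on some $D_{k_0}(z)\subset(3/2,3)\times B_2$. Lemma 5 and (17) now give $w\ge c_2a_n-c_*$ on $[0,1]\times B_1$, where $c_2\in(0,1)$ does not depend on $c_*$. Take $c_*=c_2a_n/2$. ∎

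*Proof of Theorem 4.* Normalize so that $\|u\|_\infty+K\le1/2$. Put $b=4^{1/\alpha}>2$ and
$$\mathcal C_k=[0,4^{-k}\wedge1]\times B_{b^{-k}}\qquad(k\in\mathbb Z).$$
For a large $k_1\ge1$ and a small $\gamma\le\alpha/2$, we construct nested closed intervals $I_k\supset u(\mathcal C_k)$ of length $b^{(k_1-k)\gamma}$. This implies the theorem.

For $k\le k_1$, centre the intervals at $0$. Suppose they have been constructed up to some $k\ge k_1$. With $r=b^{-k-1}$, define on $[0,3]\times\mathbb R^d$
$$v(t,y)=\frac{u(r^\alpha t,ry)-\min I_k}{|I_k|},\qquad w=(v\vee0)\wedge1 .$$
Then $v=w$ for $|y|<b$. If $b^j\le|y|<b^{j+1}$ with $j\ge1$, then $u(r^\alpha t,ry)\in I_{k-j}$. This interval contains $I_k$ and has length $b^{j\gamma}|I_k|$. Consequently
$$|v-w|(t,y)\le(|y|^\gamma-1)_+\le\frac{2\gamma}{\alpha}|y|^{\alpha/2}.$$

Let $(t,x)\in[0,3)\times B_2$, and rescale the corresponding $X$ and $\zeta$. The hypothesis holds for $v$ with error at most $3r^\alpha/|I_k|\le4^{-k_1}$. By (4), for $0\le s\le3-t$,
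$$\begin{aligned}|\mathbb Ew(t+s,X_s)-w(t,x)|&\le4^{-k_1}+\mathbb P(\zeta\le3)+\frac{2\gamma}\alpha\,\mathbb E\sup_{s'\le3}|X_{s'}|^{\alpha/2}\\&\le C(4^{-k_1}+\gamma).\end{aligned}$$
Fix $k_1$ and $\gamma$ so that this is at most $c_*$ and $b^{-\gamma}\ge1-c_*$.

Lemma 8 applies to at least one of $w$ and $1-w$. So on $[0,1]\times B_1$ the values of $v$ lie in $[c_*,1]$ or in $[0,1-c_*]$. This gives the required $I_{k+1}\subset I_k$. ∎

## 6. Proof of Theorem 1

### Part (b)

The argument applies to any family of admissible processes, one started from each point, whose transition operators $P_t$ form a semigroup on the bounded Borel functions.

Apply Theorem 4 to $u(t,x)=P_{1-t}f(x)$, with $\zeta=\infty$ and $K=0$. After translation and scaling we get, for $t>0$ and $0\le t'\le t$,
$$|P_{t'}f(y)-P_tf(x)|\le C\,t^{-\gamma/\alpha}\big(|x-y|+(t-t')^{1/\alpha}\big)^\gamma\|f\|_\infty.\tag{18}$$
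This contains (3).

Let $E\subset\mathbb R^d$ be Borel and put $a=P_1\mathbf 1_E(x)$. By (18), $P_t\mathbf 1_E(x)\ge a/2$ for $1-ca^{\alpha/\gamma}\le t\le1$. Theorem 3 then gives $a^{1+\alpha/\gamma}\le C|E|^{1/p}$. That is,
$$P_1\mathbf 1_E(x)\le C|E|^{2/q},\qquad q=2p(1+\alpha/\gamma).$$
Integration over level sets, as at the end of Section 4, gives $|P_1f(x)|\le C\|f\|_q$. Scaling completes the proof of (b).

### Part (a)

We construct a Feller process solving the martingale problem for $L_{\sigma(x)}$, for any Borel map $\sigma:\mathbb R^d\to\mathfrak S$.

Approximate $\sigma$ uniformly by Borel maps with finitely many values. If such a map equals $\sigma_k$ on $E_k$, $1\le k\le m$, replace it by
$$\sum_k\chi_k(x)\sigma_k,\qquad\chi_k=(1-\delta)\,G_\delta*\mathbf 1_{E_k}+\delta/m,$$
with $\delta$ small. A diagonal choice gives $\mathfrak S$-valued maps $\sigma^n$ of this form with $\sigma^n(x)\to\sigma(x)$ weakly for a.e. $x$.

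The functions $\chi_k^{1/\alpha}$ are bounded and Lipschitz. Let $Z^k$ be independent Lévy processes with generators $L_{\sigma_k}$. The equation
$$dX_t=\sum_k\chi_k(X_{t-})^{1/\alpha}\,dZ^k_t$$
has a unique strong solution. It is Markov and admissible, with generator $L_{\sigma^n(x)}$. Call its semigroup $P^n_t$.

Let $f\in C_c^\infty$. We have $\|P^n_tf-P^n_sf\|_\infty\le C_f|t-s|$. Together with (18), this makes the functions $P^n_tf(x)$ equicontinuous on $[0,T]\times\mathbb R^d$. By (4) they vanish as $|x|\to\infty$, uniformly in $n$ and $t\le T$.

By Arzelà–Ascoli and density, along a subsequence $P^n_tf\to P_tf$ uniformly on $[0,T]\times\mathbb R^d$, for all $T$ and all $f\in C_0(\mathbb R^d)$. The limit is a Feller semigroup. By (4) it is conservative, and $P^n_t(x,\cdot)\to P_t(x,\cdot)$ weakly.

Fix $x$ and $T$. The measures $\int_0^TP^n_t(x,\cdot)\,dt$ are tight. By Theorem 3 they have densities bounded in $L^{p/(p-1)}$. These densities therefore converge weakly in that space to a density of $\int_0^TP_t(x,\cdot)\,dt$.

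For $\phi\in C_b^2$, we have $L_{\sigma^n(\cdot)}\phi\to L_{\sigma(\cdot)}\phi$ boundedly and a.e., hence in $L^p_{\rm loc}$. So we can pass to the limit in Dynkin's formula:
$$P_T\phi(x)-\phi(x)=\int_0^TP_t\big(L_{\sigma(\cdot)}\phi\big)(x)\,dt .$$
By the Markov property, the càdlàg Feller process with semigroup $P_t$ solves the martingale problem.

When $\sigma(x)$ comes from $A(x)$, every càdlàg solution of this martingale problem has the law of a weak solution of (1). This equivalence holds for bounded Borel coefficients [Ku]. Part (a) follows.

**Remark.** Using this process in Theorem 4, with $\zeta$ its exit time from $B_1$, gives the interior estimate
$$\|u\|_{C^\gamma(B_{1/2})}\le C\Big(\|u\|_\infty+\sup_{x\in B_1}|L_{\sigma(x)}u(x)|\Big)\qquad(u\in C_b^2)$$
for every Borel $\sigma:\mathbb R^d\to\mathfrak S$. Theorem 4 also applies to bounded harmonic functions. Under (2), it removes the dependence on the modulus of continuity from the main theorem of [BC2].

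### Part (c)

Fix $0<\beta<\min(\alpha,1)$.

**Claim.** There is $C_0$ such that for each $\varepsilon\in(0,1)$ there is $r_0>0$ with the following property. If $r\le r_0$, $|x-x_0|\le r$, and $g$ is bounded and Borel with $|g(y)|\le(1+|y-x_0|/r)^\beta$, then
$$|P_{2r^\alpha}g(x)-P_{2r^\alpha}g(x_0)|\le C_0\frac{|x-x_0|}{r}+\varepsilon.\tag{19}$$

*Proof.* Rescale to $x_0=0$ and $r=1$. The coefficient becomes $\widetilde A=A(x_0+r\,\cdot)$.

By (4), cutting off $g$ outside a ball of radius depending on $\varepsilon$ changes $P_2g$ on $\overline B_1$ by at most $\varepsilon/8$. After this cutoff, $\|g\|_\infty\le C_\varepsilon$. Part (b) then gives $\|P_1g\|_{C^\gamma}\le C_\varepsilon$, and (4) gives $|P_1g(y)|\le C(1+|y|)^\beta$. Mollification yields $\phi\in C_b^\infty$ with
$$\|\phi-P_1g\|_\infty\le\varepsilon/8,\qquad\|\phi\|_{C^2}\le C_\varepsilon,\qquad|\phi(y)|\le C(1+|y|)^\beta,$$
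where the last constant does not depend on $\varepsilon$.

Let $A_0$ be a value of $A$, and let $T_t$ be the semigroup of $A_0Z$. Put
$$\varpi(a)=\int_0^\infty\min(\rho^2,a\rho,1)\,\rho^{-1-\alpha}\,d\rho .$$
This function is bounded and tends to $0$ as $a\to0$. On $T_{1-s}\phi$, the generators of $X$ and $A_0Z$ differ at $y$ by at most $C_\varepsilon\varpi(|\widetilde A(y)-A_0|)$. Apply Itô's formula to $T_{1-s}\phi(X_s)$, and then (4) and Theorem 3. For $R\ge2$ we get
$$\sup_{\overline B_1}|P_1\phi-T_1\phi|\le C_\varepsilon\Big(R^{-\alpha}+\big\|\varpi(|\widetilde A-A_0|)\big\|_{L^p(B_R)}\Big).$$

First fix $R$ large. By the VMO condition we can choose $A_0$ so that $\int_{B_R}|\widetilde A-A_0|\to0$ as $r\to0$, uniformly in $x_0$. So the right side is at most $\varepsilon/8$ for $r\le r_0$.

Finally, the density $k$ of $Z_1$ satisfies $\int(1+|y|)^\beta|\nabla k(y)|\,dy<\infty$ [CHZ, Lemma 3.2]. Hence $|\nabla T_1\phi|\le C_0$ on $\overline B_1$, with $C_0$ independent of $\varepsilon$. Adding the errors proves (19). ∎

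Since $\beta<1$, we can fix $\theta,\varepsilon\in(0,1)$ with $C_0\theta+\varepsilon\le\theta^\beta$. Let $\|f\|_\infty\le1$, let $r_1\le\theta r_0$, and put
$$t_k=2\sum_{0\le j<k}(\theta^{j-1}r_1)^\alpha .$$
We show by induction on $k$ that
$$|P_tf(x)-P_tf(y)|\le2(\rho/r_1)^\beta\quad\text{if }t\ge t_k,\ |x-y|\le\rho,\ \rho\ge\theta^kr_1.\tag{20}$$

This is trivial for $k=0$. For the inductive step, it suffices to consider $\theta^{k+1}r_1\le\rho\le\theta^kr_1$ and $t\ge t_{k+1}$. Put $r=\rho/\theta$. Then $\theta^kr_1\le r\le r_0$ and $t-2r^\alpha\ge t_k$. By (20), the function
$$g=\frac{P_{t-2r^\alpha}f-P_{t-2r^\alpha}f(y)}{2(r/r_1)^\beta}$$
satisfies the hypothesis of the Claim with $x_0=y$. Therefore
$$|P_tf(x)-P_tf(y)|\le2(r/r_1)^\beta(C_0\theta+\varepsilon)\le2(\rho/r_1)^\beta,$$
which completes the induction.

We have $\sup_kt_k=C_1r_1^\alpha$ for a constant $C_1$. Given $t>0$, take $r_1=\min(\theta r_0,(t/C_1)^{1/\alpha})$. Then (20) holds for all $k$, and so
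$$|P_tf(x)-P_tf(y)|\le C(t\wedge1)^{-\beta/\alpha}|x-y|^\beta .$$
This proves (c). ∎

## 7. Proof of Proposition 2

In both parts, $L$ denotes the generator of (1).

**(i)** Choose $\beta\in(0,\alpha)$ with $\beta<\gamma(1-\beta/\alpha)$. For $x\ne0$, let $A(x)$ have columns $Kx/|x|$ and $x^\perp/|x|$, where $K>0$ is chosen below. Put $A(0)=I$.

In polar coordinates let $u=|x|^\beta\cos2\vartheta$, with $u(0)=0$. Direct substitution gives, for $x\neq0$,
$$Lu=c\,\big(K^\alpha\ell(\beta)+\tilde\ell(\beta)\big)|x|^{-\alpha}u,$$
where
$$\ell(\beta)=\int_0^\infty\frac{|1+w|^\beta+|1-w|^\beta-2}{w^{1+\alpha}}\,dw,$$
$$\tilde\ell(\beta)=2\int_0^\infty\frac{(1+w^2)^{\beta/2-1}(1-w^2)-1}{w^{1+\alpha}}\,dw<0 .$$
The function $\ell$ is strictly convex on $(-1,\alpha)$ and vanishes at $0$. It also vanishes at $\alpha-1$, because $|w|^{\alpha-1}$ is the one-dimensional Riesz kernel. Hence $\ell(\beta)>0$, and we choose $K$ so that $Lu=0$ away from the origin.

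For $h=|x|^{\alpha-1}$, the radial part of $Lh$ vanishes and the tangential part is negative. Take $h_\delta\in C_b^2$ with $h_\delta=h$ outside $B_\delta$ and $\delta^{\alpha-1}\le h_\delta\le h$ in $B_\delta$. Then $Lh_\delta\le0$ outside $B_\delta$. By optional stopping, a solution started at $x\ne0$ hits $\overline B_\delta$ with probability at most $(\delta/|x|)^{1-\alpha}$.

Let $S$ be the exit time from $\{\delta<|y|<1/\delta\}$. Apply Dynkin's formula to smooth cutoffs of $u$ and use dominated convergence. This gives $\mathbb E^xu(X_{1\wedge S})=u(x)$. Now let $\delta\to0$, using the hitting bound and (4). We obtain $\mathbb E^xu(X_1)=u(x)$ for all $x\ne0$.

Suppose (3) holds at $t=1$. Apply it to $u\mathbf 1_{B_R}$ at the points $(\varepsilon,0)$ and $(0,\varepsilon)$, and bound the remaining part of $u$ by (4). This gives
$$2\varepsilon^\beta\le C\varepsilon^\gamma R^\beta+CR^{\beta-\alpha}.$$
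With $R=\varepsilon^{-\gamma/\alpha}$, it reads $\varepsilon^\beta\le C\varepsilon^{\gamma(1-\beta/\alpha)}$. This is false for small $\varepsilon$.

**(ii)** Take
$$A(x)=\begin{pmatrix}1&\sin x_1\\0&1\end{pmatrix},\qquad f(x)=\cos x_1 .$$
The first coordinate of $X$ solves an autonomous equation, so $P_tf$ depends only on $x_1$. On such functions $L=(1+|\sin x_1|^\alpha)D$, where $D$ is the one-dimensional stable generator.

Suppose (3) holds for $t\le1$ with some $\gamma\in(2\alpha,1]$. For $0<s<t\le1$, the function $v=\int_s^tP_\tau f\,d\tau$ is bounded and $\gamma$-Hölder. Hence
$$|Dv(a)-Dv(b)|\le C\int_0^\infty\min(w,|a-b|)^\gamma\,\frac{dw}{w^{1+\alpha}}=C'|a-b|^{\gamma-\alpha}.$$
Dynkin's formula extends to $v$ by mollification. Therefore
$$(1+|\sin x_1|^\alpha)Dv=\lim_{h\to0}\frac{P_hv-v}h=P_tf-P_sf .$$
The right side is $\gamma$-Hölder. Subtracting $Dv$, we see that $|\sin x_1|^\alpha Dv(x_1)$ is $(\gamma-\alpha)$-Hölder. Since $\gamma-\alpha>\alpha$, this forces $Dv(0)=0$.

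Thus $P_tf(0)=P_sf(0)$. Letting $s\to0$ gives $P_tf(0)=f(0)$ for all $t\le1$. This contradicts $Lf(0)<0$. ∎

## References

[ABP] *A counterexample to integral Aleksandrov–Bakelman–Pucci estimates for a nonlocal operator*, arXiv:2610.16162.

[BC1] R. F. Bass, Z.-Q. Chen, *Systems of equations driven by stable processes*, Probab. Theory Related Fields 134 (2006), 175–214.

[BC2] R. F. Bass, Z.-Q. Chen, *Regularity of harmonic functions for a class of singular stable-like processes*, Math. Z. 266 (2010); arXiv:0904.3518.

[BKR] V. I. Bogachev, N. V. Krylov, M. Röckner, *Regularity of invariant measures: the case of non-constant diffusion part*, J. Funct. Anal. 138 (1996).

[BL] R. F. Bass, D. A. Levin, *Harnack inequalities for jump processes*, Potential Anal. 17 (2002).

[CHZ] Z.-Q. Chen, Z. Hao, X. Zhang, *Hölder regularity and gradient estimates for SDEs driven by cylindrical α-stable processes*, Electron. J. Probab. 25 (2020), no. 137; arXiv:2001.03873.

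[CS] L. Caffarelli, L. Silvestre, *Regularity theory for fully nonlinear integro-differential equations*, Comm. Pure Appl. Math. 62 (2009).

[CT] T. M. Cover, J. A. Thomas, *Elements of Information Theory*, 2nd ed., Wiley, 2006.

[GS] N. Guillen, R. W. Schwab, *Aleksandrov–Bakelman–Pucci type estimates for integro-differential equations*, Arch. Ration. Mech. Anal. 206 (2012).

[H] M. Hochman, *On self-similar sets with overlaps and inverse theorems for entropy*, Ann. of Math. 180 (2014).

[HZ] Z. Hao, X. Zhang, *Harnack estimates for nondivergence kinetic equations*, arXiv:2609.15534.

[KKR] T. Kulczycki, A. Kulik, M. Ryznar, *On weak solution of SDE driven by inhomogeneous singular Lévy noise*, Trans. Amer. Math. Soc. 375 (2022).

[KKS] V. Knopova, A. Kulik, R. L. Schilling, *Construction and heat kernel estimates of general stable-like Markov processes*, Dissertationes Math. 569 (2021); arXiv:2005.08491.

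[KRS] T. Kulczycki, M. Ryznar, P. Sztonyk, *Strong Feller property for SDEs driven by multiplicative cylindrical stable noise*, Potential Anal. 55 (2021), 75–126; arXiv:1811.05960.

[KS] N. V. Krylov, M. V. Safonov, *An estimate for the probability of a diffusion process hitting a set of positive measure*, Dokl. Akad. Nauk SSSR 245 (1979).

[Ku] T. G. Kurtz, *Equivalence of stochastic equations and martingale problems*, in *Stochastic Analysis 2010*, Springer, 2011.

[SS] R. W. Schwab, L. Silvestre, *Regularity for parabolic integro-differential equations with very irregular kernels*, Anal. PDE 9 (2016).

[VM] *Concentration phenomena and the Vanishing Mass Conjecture*, arXiv:2608.20899.
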